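\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\DC}{\mathcal{D}_C}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ta}{\theta}
\newcommand{\om}{\omega}
\newcommand{\Da}{\Delta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Non-ergodic rational maps]
{Non-ergodic rational maps whose Julia set is the whole sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lyubich asked whether a rational map whose Julia set is the whole sphere must be
ergodic with respect to Lebesgue measure. We show that the answer is negative.
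Our main examples are quadratic rational maps with two Cremer fixed points, for
which the sphere splits into two invariant sets, each of positive area in every
open set. Such maps are dense among quadratic rational maps with two neutral
fixed points. We also give, in every degree $d\ge 2$, a map with empty Fatou set
and $2d-2$ disjoint invariant sets of positive area, for which almost no orbit
is dense.
\end{abstract}

\maketitle

\section{Introduction}

Nowhere dense Julia sets of positive area were first constructed by Buff and
Ch\'eritat \cite{bc12}. Further examples are due to Avila and Lyubich
\cite{al22}, and arithmetic conditions for positive area are studied in
\cite{qq26}. A much older source of Julia sets of positive area is the class of
rational maps with empty Fatou set. Such a map is topologically mixing on the
sphere, and one may ask whether it is also indecomposable in the sense of
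measure. A rational map $f$ is \emph{ergodic} if every measurable set $A$ with
$f^{-1}(A)=A$ has zero or full area.

The situation is simplest when the dynamics expands. Latt\`es maps are ergodic,
and Rees \cite{ree86} found a set of ergodic maps which has positive measure in
the space of rational maps of any given degree. For an arbitrary map there is the
following alternative, due to Lyubich \cite{lyu83}; see
\cite[Theorem 3.9]{mcm94}. We write $J(f)$ for the Julia set and $PC(f)$ for the
closure of the postcritical set.

\begin{theorem}\label{old}
Let $f$ be a rational map of degree at least $2$. Then either $J(f)=\hC$ and $f$
is ergodic, or the spherical distance from $f^n(z)$ to $PC(f)$ tends to $0$ for
almost every $z\in J(f)$.
\end{theorem}

This leaves open what happens when $J(f)=\hC$ and the critical points are
strongly recurrent. In the problem list \cite{lyu92}, Lyubich asked the following
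about maps of degree $d$ with $J(f)=\hC$. Is $f$ ergodic? If not, does it have at
most $2d-2$ ergodic components? Is almost every orbit dense, and is $f$
conservative, that is, does Poincar\'e recurrence hold for Lebesgue measure? For
comparison, unimodal interval maps with negative Schwarzian derivative and no
periodic attractors are ergodic \cite{bl91}, whereas the transcendental map $e^z$
is not \cite{lyu87}.

We study these questions in the family
$$F_{\la,\mu}(z)=\frac{z(z+\la)}{1+\mu z},\qquad \la\mu\ne 1,$$
which has fixed points at $0$ and $\infty$ with multipliers $\la$ and $\mu$ (see
\cite{mil93}). Call $(\la,\mu)$ a \emph{tame pair} if $\la\mu\neq1$ and
$\la=e^{2\pi i\ta}$, $\mu=e^{2\pi i\ta'}$ with $\ta,\ta'$ irrational of bounded
type. Yampolsky and Zakeri \cite{yz01} proved that $F_{\la,\mu}$ is then the
mating of two Siegel polynomials. The pullbacks of its two Siegel disks form two
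open invariant sets $X(\la,\mu)\ni0$ and $Y(\la,\mu)\ni\infty$, which together
have full area. Our main result says that both Siegel disks can be destroyed
while this partition survives in the sense of measure. Below $m$ is the spherical
area, normalized so that $m(\hC)=1$.

\begin{theorem}\label{main}
Let $(\la_0,\mu_0)$ be a tame pair and $\e>0$. There is a pair $(\la,\mu)$ within
$\e$ of $(\la_0,\mu_0)$ such that $F=F_{\la,\mu}$ has the following properties.
\begin{enumerate}
\item Both $0$ and $\infty$ are Cremer points, and $J(F)=\hC$.
\item There are times $t_n\to\infty$ such that for almost every $z$ the measures
$\frac1{t_n}\sum_{k<t_n}\de_{F^k(z)}$ converge either to $\de_0$ or to
$\de_\infty$.
\item The sets $A$ and $A'$ on which these two alternatives hold are completely
invariant, each has positive area in every non-empty open set, and
$m(A\,\triangle\,X(\la_0,\mu_0))<\e$.
\end{enumerate}
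In particular, $F$ is not ergodic.
\end{theorem}

We start from Siegel disks of bounded type, as do Blokh, Buff, Ch\'eritat and
Oversteegen \cite{bbco}.
They study a Cremer polynomial through a nearby Siegel polynomial of bounded
type: they record finitely many pullbacks of the Siegel disk, and use the
semicontinuity of the postcritical set to carry this finite pattern over to the
perturbed map. We work with two Siegel disks at once, and we record the
area covered by the pullbacks rather than their intersections.

The difficulty is that the available perturbation theory concerns polynomials.
It passes to $F_{\la,\mu}$ by quasiconformal conjugacy when $|\mu|<1$, but the
dilatation bound blows up as $|\mu|\to1$. The map $F$ of Theorem~\ref{main} has
no quadratic-like restriction at all, since such a restriction of a quadratic
rational map forces an attracting fixed point outside its domain. Our way around
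this is that a suitably weighted area of the pullbacks of one Siegel disk is
subharmonic in the multiplier of the other fixed point. An estimate at one
parameter with $|\mu|<1$ then gives an estimate at most nearby parameters with
$|\mu|=1$. Harmonic dependence under holomorphic motions was used for area by
Astala \cite{ast94}, and for the size of Siegel disks by Sullivan (see
\cite{zak16}) and by Buff and Ch\'eritat \cite{bc11}.

If one allows Cremer cycles of high period, then quadratic-like restrictions of
iterates are available and more can be said. The next theorem is a short
combination of results from \cite{ac18,bc12,gau14}; we have not seen it stated.

\begin{theorem}\label{many}
For every $d\ge2$ there is a rational map $f$ of degree $d$ with $J(f)=\hC$ and
with $2d-2$ Cremer cycles such that almost every orbit equidistributes on one of
these cycles, and each cycle occurs for a set of points of positive area. Almost
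no orbit is dense, and $f$ is not conservative.
\end{theorem}

Thus the questions on ergodicity, density of orbits and conservativity all have
negative answers, and the proposed bound $2d-2$ cannot be lowered in any degree.
We do not prove that bound, and we do not know whether $F$ is ergodic on each of
the sets $A$ and $A'$.

\section{Preliminaries}

\subsection{General facts and notation}

We write $\D$ for the unit disk, $B(z,s)$ for a Euclidean disk, and $|S|$ for the
Euclidean area of $S\subset\C$. An irrational number $\ta=[a_1,a_2,\dots]$ is
identified with the multiplier $e^{2\pi i\ta}$. The denominators of its
convergents are $q_j$, its Brjuno sum is
$\mathcal B(\ta)=\sum_j q_j^{-1}\log q_{j+1}$, and $\|x\|$ is the distance from
$x$ to $\mathbb Z$. For $C\ge2$ let $\DC$ be the set of irrationals with
$q_{j+1}\le Cq_j^3$ for all $j$. If $\ta\in\DC$, then $\|k\ta\|\ge1/(2Ck^3)$ for
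all $k\ge1$, and the bounded type numbers $[a_1,\dots,a_n,1,1,\dots]$ belong to
$\DC$ and converge to $\ta$.

\begin{lemma}\label{dens}
If $\ta_0$ is of bounded type, then for large $C$ it belongs to $\DC$ and is a
Lebesgue density point of $\DC$.
\end{lemma}

\begin{proof}
We have $\|k\ta_0\|\ge c/k$ for some $c>0$. Let $|\ta-\ta_0|\le\ell$ and
$k_0=(c/2\ell)^{1/2}$. For $k\le k_0$ we get $\|k\ta\|\ge c/(2k)$. For $k>k_0$,
the set of such $\ta$ with $\|k\ta\|<c/(2k^3)$ has length at most
$(2k\ell+2)c/k^4$, and the sum of these lengths is $o(\ell)$. Every remaining
$\ta$ satisfies $q_{j+1}\le 2q_j^3/c$, because $\|q_j\ta\|<1/q_{j+1}$.
\end{proof}

We use Siegel's theorem in the perturbative form given by its proof via Newton's
method (see \cite[\S II.6]{cg93}).

\begin{theorem}\label{kam}
Given $C$ and $s<1$, there is $\eta>0$ with the following property. If $g$ is
holomorphic on $\D$, $g(0)=0$, $g'(0)\in\DC$ and $|g(w)-g'(0)w|<\eta$ on $\D$,
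then $g$ has a Siegel disk containing $B(0,s)$.
\end{theorem}

We also need two bounds on the conformal radius $r$ of a Siegel disk at $0$ with
rotation number $\ta$. There is an absolute constant $C_0$ such that
\begin{equation}\label{radius}
\begin{aligned}
\log r&\ge-\mathcal B(\ta)-C_0&&\text{for every map univalent on }B(0,1/3),\\
\log r&\le-\mathcal B(\ta)+C_0&&\text{for the polynomial }e^{2\pi i\ta}z+z^2.
\end{aligned}
\end{equation}
These are due to Yoccoz \cite{yoc95} and to Buff and Ch\'eritat \cite{bc04},
respectively.

\subsection{Siegel polynomials}\label{siegel}

Let $P_\la(z)=\la z+z^2$, with filled Julia set $K_\la$. In this subsection
$\la=e^{2\pi i\ta}$, where $\ta=[a_1,a_2,\dots]$ is of bounded type. The Siegel
disk $\Da$ of $P_\la$ is then a quasidisk whose boundary contains the critical
point (Douady, Ghys, Herman, \'Swi\c{a}tek), and $|J(P_\la)|=0$ by \cite{pet96}.
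Set
$$\al_n=[a_1,\dots,a_n,A_n,1,1,\dots],\qquad A_n=\lceil\exp (q_n^2)\rceil,\qquad
\la_n=e^{2\pi i\al_n}.$$
We call $(\la_n)$ the \emph{standard perturbations} of $\la$. They are of bounded
type, $\la_n\to\la$, and $\mathcal B(\al_n)\ge q_n\to\infty$. Note that
$(\log A_n)^{1/q_n}\to1$. Let $V(\de)$ be the open $\de$-neighborhood of
$\ol\Da$, and let $K(\de)$ be the set of points whose $P_\la$-orbit stays in
$V(\de)$.

\begin{theorem}\label{known}
With this notation the following hold.
\begin{enumerate}
\item[(a)] \textup{(Buff--Ch\'eritat \cite{bc12})} Let $\Da'_n\subset\Da$ be the
Siegel disk of the restriction of $P_{\la_n}$ to $\Da$. Then
$\liminf_n|U\cap\Da'_n|\ge|U|/2$ for every open set $U\subset\Da$.
\item[(b)] \textup{(Dudko--Lyubich \cite[\S1.2, Property (III)]{dl22},
\cite{dl26})} The closed Siegel disks of $P_{\la_n}$ converge to $\ol\Da$ in the
Hausdorff metric. In particular, for every $\de>0$ we have
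$PC(P_{\la_n})\cap\C\subset V(\de)$ for large $n$.
\item[(c)] \textup{(McMullen \cite{mcm98})} For every $\de>0$, the density of
$K(\de)$ in $B(x,s)$ tends to $1$ as $s\to0$, uniformly in $x\in\partial\Da$.
\end{enumerate}
\end{theorem}

Part (a) holds for all Brjuno numbers $\ta$ under the condition
$\limsup(\log A_n)^{1/q_n}\le1$. Part (b) is a case of the continuous dependence
of the Mother Hedgehog on the sequence of partial quotients. For rotation numbers
of high type, the inclusion in (b) is proved in \cite{bc12} and is the main input
of \cite{bbco}. We need it with no restriction on the initial partial quotients.
The next lemma is the concluding argument of \cite{bc12}; we repeat it because
there it is stated only for high type.

\begin{lemma}\label{area}
We have $|K_\la\sm K_{\la_n}|\to0$.
\end{lemma}

\begin{proof}
Write $P=P_\la$ and $P_n=P_{\la_n}$. Let $G_n(\de)$ be the set of points whose
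$P_n$-orbit does not stay in $V(\de)$, and put
$e(\de)=\limsup_n|G_n(\de)\cap\Da|$. We show that there is an absolute constant
$c>0$ such that for each $\de\in(0,1)$ there is $\de'\in(0,\de)$ with
$e(\de')\ge(1+c)e(\de)$.

Almost every $x\in K(\de/2)$ satisfies $P^j(x)\in\Da$ for some $j$. Let $D$ be a
small disk about $x$. Then $P^j$ maps $D$ univalently into $\Da$, and
$P_n^j\to P^j$. For large $n$ the set $D\cap P_n^{-j}(\Da_n')$ is disjoint from
$G_n(\de)$. By (a) and a change of variables, every weak-$*$ limit of the
indicator functions of $\C\sm G_n(\de)$ is therefore at least $1/2$ almost
everywhere on $K(\de/2)$.

Use (c) to choose $s<\de/8$ so that $K(\de/2)$ has density at least $1/2$ in
$B(w,s/8)$ whenever $s\le\dist(w,\ol\Da)\le7s$. These points $w$ form a compact
set. Hence for large $n$ the set $\C\sm G_n(\de)$ has density at least $1/5$ in
all these disks.

Let $Q\subset\Da$ be compact, let $n$ be large, and let $z\in Q\cap G_n(\de)$. Let
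$w=P_n^k(z)$ be the first point of the orbit outside $V(s)$. Since
$P(\ol\Da)=\ol\Da$ and $|P'|\le6$ on $V(s)$, we have $\dist(w,\ol\Da)\le7s$. By
(b), the branch $\chi$ of $P_n^{-k}$ with $\chi(w)=z$ is univalent on $B(w,s/2)$.
Put $D_z=\chi(B(w,s/8))$. Then $D_z\subset G_n(s/2)$.

Each of the univalent maps $P_n^j\circ\chi$, $0\le j\le k$, omits $\Da_n'$,
because $\Da_n'$ is invariant and $B(w,s/2)$ misses $\Da$. By (a), the distance
from points of $\Da$ to $\Da_n'$ tends to $0$ uniformly. Koebe's theorem now shows
that $P_n^j(D_z)\subset V(5s)\subset V(\de)$ for $j<k$, and that $\diam D_z\to0$
uniformly as $n\to\infty$. In particular $D_z\subset\Da$. It also shows that
$$|D_z\sm G_n(\de)|\ge c_1(\diam D_z)^2$$
with an absolute constant $c_1>0$. Apply Vitali's covering lemma to the disks
$B(z,\diam D_z)$. We obtain an absolute $c>0$ with
$$|\Da\cap G_n(s/2)\sm G_n(\de)|\ge c\,|Q\cap G_n(\de)|.$$
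Letting $n\to\infty$ and then exhausting $\Da$ by the sets $Q$, we get
$e(s/2)\ge(1+c)e(\de)$.

Since $e\le|\Da|$, it follows that $e\equiv0$. Hence $|\Da\sm K_{\la_n}|\to0$. Up
to a null set, $K_\la$ is a countable union of disks which iterates of $P$ map
univalently into $\Da$. The same change of variables as above finishes the proof.
\end{proof}

\subsection{Quadratic rational maps}

From now on $|\la|,|\mu|\le1$ and $\la\mu\ne1$. We have $F_{\la,0}=P_\la$, and
$z\mapsto1/z$ conjugates $F_{\la,\mu}$ to $F_{\mu,\la}$. Thus every statement
about $0$ has a counterpart at $\infty$. Two distinct points $z,z'$ have the same
image only if $z+z'+\la+\mu zz'=0$. So $F_{\la,\mu}$ is univalent on $B(0,1/3)$
when $|\la|=1$. If $\mu\ne1$, the third fixed point is $\beta=(1-\la)/(1-\mu)$.
Moreover,
$$F_{\la,\mu}(-\la)=0,\qquad F_{\la,\mu}(-1)=\beta,\qquad
F_{\la,\mu}(-1/\mu)=\infty .$$
By Shishikura \cite{shi87}, a quadratic rational map has at most two
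non-repelling cycles and no Herman rings. Hence all cycles of $F_{\la,\mu}$ other
than $0$ and $\infty$ are repelling.

If $\la\in\DC$ for some $C$, let $r(\la,\mu)$ be the conformal radius of the
Siegel disk at $0$, and let $X(\la,\mu)$ be the union of all pullbacks of this
disk. Define $Y(\la,\mu)$ in the same way at $\infty$ if $\mu\in\DC$. If $|\mu|<1$,
let $Y(\la,\mu)$ be the attracting basin of $\infty$. This basin is connected,
since the immediate basin contains a critical point and so is completely
invariant. The sets $X$ and $Y$ are open and disjoint.

\begin{theorem}\label{full}
If $(\la,\mu)$ is tame, then $m(X(\la,\mu)\cup Y(\la,\mu))=1$.
\end{theorem}

Indeed, the complement of $X\cup Y$ is the Julia set. By \cite{yz01}, the two
Siegel disks are quasidisks and the two critical points lie on their boundaries.
The Julia set of a rational map whose postcritical set consists of boundaries of
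bounded type Siegel disks has zero area; see \cite{lim23}, which extends
\cite{pet96,mcm98}.

The next lemma says that a finite pattern of pullbacks persists.

\begin{lemma}\label{persist}
Let $\la\in\DC$ and let $E\subset X(\la,\mu)$ be compact. Then
$E\subset X(\la',\mu')$ for all $(\la',\mu')$ near $(\la,\mu)$ with $\la'\in\DC$.
Also, $r(\la,\mu)$ is lower semicontinuous in $\mu$.
\end{lemma}

\begin{proof}
Let $\psi$ be a conformal map from $\D$ onto the Siegel disk with $\psi(0)=0$.
There are $k$ and $s<s'<1$ with $F_{\la,\mu}^k(E)\subset\psi(B(0,s))$. On
$B(0,s')$ the map $\psi^{-1}\circ F_{\la',\mu'}\circ\psi$ is uniformly close to a
rotation. By Theorem~\ref{kam}, the Siegel disk of $F_{\la',\mu'}$ contains
$\psi(B(0,s))$. Both claims follow, as $s$ can be taken close to $1$.
\end{proof}

When $|\mu|<1$, the map $F_{\la,\mu}$ is a deformation of $P_\la$.

\begin{lemma}\label{motion}
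Let $\la$ be of bounded type.
\begin{enumerate}
\item For $\mu\in\D$ there is a $\frac{1+|\mu|}{1-|\mu|}$-quasiconformal
homeomorphism $H_{\la,\mu}$ of $\hC$ which fixes $0$ and $\infty$, conjugates
$P_\la$ to $F_{\la,\mu}$ on their Julia sets, and maps $\inte K_\la$ onto
$X(\la,\mu)$.
\item The components of $X(\la,\mu)$ are the images of univalent maps
$\psi_{j,\mu}:\D\to\C$, $j\ge0$, which depend holomorphically on $\mu\in\D$. They
satisfy $\psi_{0,\mu}(\la w)=F_{\la,\mu}(\psi_{0,\mu}(w))$ and
$F_{\la,\mu}^{k_j}\circ\psi_{j,\mu}=\psi_{0,\mu}$, with $k_j$ independent of $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
No cycle changes its type as $\mu$ varies in $\D$. By \cite{mss83}, the Julia set
moves holomorphically over $\D$, and the motion conjugates the dynamics. Let $0$
and $\infty$ stay fixed, and extend the motion to $\hC$ by \cite{slo91}. The
resulting maps $H_{\la,\mu}$ send the basin of $\infty$ onto the connected set
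$Y(\la,\mu)$. This gives (1).

The proof of (2) is Sullivan's argument. The Siegel disk of $F_{\la,\mu}$ is the
Jordan domain $H_{\la,\mu}(\Da)$. Its boundary contains a critical point $c(\mu)$,
which is holomorphic in $\mu$. Let $\psi_{0,\mu}$ be the Riemann map with
$\psi_{0,\mu}(0)=0$ and $\psi_{0,\mu}(1)=c(\mu)$. Since the rotation by $\la$ is
uniquely ergodic, the $l$-th Taylor coefficient of $\psi_{0,\mu}$ is
$$\lim_{N\to\infty}\frac1N\sum_{k<N}\la^{-lk}F_{\la,\mu}^k(c(\mu)).$$
These averages are holomorphic and locally bounded in $\mu$, so $\psi_{0,\mu}$ is
holomorphic in $\mu$. One critical point lies in the Julia set and the other in
$Y(\la,\mu)$. Hence all solutions $z$ of $F_{\la,\mu}^k(z)=\psi_{0,\mu}(w)$ are
single-valued holomorphic functions of $(\mu,w)\in\D\times\D$. These solutions
provide the maps $\psi_{j,\mu}$.
\end{proof}

\section{Main theorem}

In this section we prove Theorems~\ref{main} and~\ref{many}. We first transfer
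Lemma~\ref{area} to parameters with $|\mu|<1$.

\begin{lemma}\label{inside}
Let $\la$ be of bounded type, with standard perturbations $\la_n$. Let $\mu\in\D$
and let $E\subset X(\la,\mu)$ be compact. Then $m(E\sm X(\la_n,\mu))\to0$.
\end{lemma}

\begin{proof}
The maps $H_n=H_{\la_n,\mu}$ are uniformly quasiconformal, fix $0$ and $\infty$,
and send $1-\la_n$ to $(1-\la_n)/(1-\mu)$. It is enough to consider a subsequence
along which they converge to a homeomorphism $H$. For each $k$, the map $H_n$
sends the fixed points of $P_{\la_n}^k$ onto those of $F_{\la_n,\mu}^k$. So $H$
sends the periodic points of $P_\la$ onto those of $F_{\la,\mu}$. Therefore
$H(J(P_\la))=J(F_{\la,\mu})$, and hence $H(\inte K_\la)=X(\la,\mu)$.

It follows that $H_n^{-1}(E)\subset K_\la$ for large $n$, so that
$$E\sm X(\la_n,\mu)\subset H_n\bigl((K_\la\sm K_{\la_n})\cup J(P_{\la_n})\bigr).$$
The area of the set to which $H_n$ is applied tends to $0$ by Lemma~\ref{area}.
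The area of its image tends to $0$ by the area distortion theorem \cite{ast94}.
\end{proof}

To reach the circle $|\mu|=1$ we replace spherical area by a measure with a
holomorphic weight. For $\la\ne1$ and $\mu\neq0,1$ put
$$Q_{\la,\mu}(z)=\frac1{(z+1)(1+\mu z)(z-\beta)},\qquad
\nu_{\la,\mu}=|Q_{\la,\mu}(z)|\,dx\,dy .$$
The three poles are distinct. So $\nu_{\la,\mu}$ is a finite measure, equivalent
to $m$, and it depends continuously on $(\la,\mu)$ in total variation. None of the
poles lies in $X(\la,\mu)$, since each is mapped to $\beta$ or to $\infty$. Define
$$a_\la(\mu)=\nu_{\la,\mu}(X(\la,\mu)).$$
For $\la$ of bounded type this function of $\mu$ is lower semicontinuous by
Lemma~\ref{persist}.

\begin{lemma}\label{submean}
Let $\la$ be of bounded type. Let $\Omega=\D\cap B(\mu_0,\rho)$, where $|\mu_0|=1$
and $\ol\Omega$ avoids $0$, $1$ and $1/\la$. If $\om$ is the harmonic measure of
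$\Omega$ at a point $\mu_*\in\Omega$, then
$$a_\la(\mu_*)\le\int_{\partial\Omega}a_\la\,d\om .$$
\end{lemma}

\begin{proof}
Fix $N\ge2$, and let $D_N$ be the closed disk $\{|w|\le1-1/N\}$. For
$\mu\in\Omega$ let $Z_\mu=\bigcup_{j\le N}\psi_{j,\mu}(D_N)$. The function
$$b_N(\mu)=\nu_{\la,\mu}(Z_\mu)=\sum_{j\le N}\int_{D_N}
\bigl|Q_{\la,\mu}(\psi_{j,\mu})\,(\psi_{j,\mu}')^2\bigr|\,dx\,dy$$
is bounded on $\Omega$. It is subharmonic, because each integrand is the modulus
of a holomorphic function of $\mu$.

Let $\mu_i\in\Omega$ converge to $\mu\in\partial\Omega$. The univalent maps
$\psi_{0,\mu_i}$ fix $0$ and omit $-\la$ and $\infty$, so along a subsequence they
converge locally uniformly. The limit $\psi$ is either zero or a linearizing map
for $F_{\la,\mu}$. In both cases $\psi(D_N)$ is a compact subset of the Siegel
disk of $F_{\la,\mu}$. For $k=\max_{j\le N}k_j$ we have
$F_{\la,\mu_i}^k(Z_{\mu_i})\subset\psi_{0,\mu_i}(D_N)$. Hence all limit points of
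the sets $Z_{\mu_i}$ lie in the open set $X(\la,\mu)$, and so
$Z_{\mu_i}\subset X(\la,\mu)$ for large $i$.

This shows that the upper limit of $b_N$ at every $\mu\in\partial\Omega$ is at
most $a_\la(\mu)$. Therefore $b_N(\mu_*)\le\int a_\la\,d\om$. Finally,
$b_N(\mu_*)\to a_\la(\mu_*)$ as $N\to\infty$.
\end{proof}

We also have to know that the perturbed Siegel disks are small for most $\mu$ on
the circle.

\begin{lemma}\label{small}
Let $\la_n$ be the standard perturbations of a bounded type $\la$, and let $\e>0$.
Then the length of the set $\{\mu\in\partial\D: r(\la_n,\mu)\ge\e\}$ tends to $0$.
\end{lemma}

\begin{proof}
Put $g_n(\mu)=\log r(\la_n,\mu)+\mathcal B(\al_n)+C_0$. By \eqref{radius} we have
$g_n\ge0$ and $g_n(0)\le2C_0$. By Lemma~\ref{motion}, $r(\la_n,\mu)$ is the
modulus of a non-vanishing holomorphic function on $\D$, so $g_n$ is harmonic
there. By Lemma~\ref{persist} and Fatou's lemma, the mean of $g_n$ over
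$\partial\D$ is at most $2C_0$. On the set in question
$g_n\ge\mathcal B(\al_n)+\log\e$, and this bound tends to infinity.
\end{proof}

The following lemma is the inductive step of the construction.

\begin{lemma}\label{step}
Let $(\la_0,\mu_0)$ be tame and $\e>0$. There is a tame pair $(\la',\mu')$ within
$\e$ of $(\la_0,\mu_0)$ such that
$$m\bigl(X(\la_0,\mu_0)\sm X(\la',\mu')\bigr)<\e,\qquad
m\bigl(Y(\la_0,\mu_0)\sm Y(\la',\mu')\bigr)<\e,$$
and $F_{\la',\mu'}$ has a repelling periodic point $z$ with $0<|z|<\e$.
\end{lemma}

\begin{proof}
Write $X_0=X(\la_0,\mu_0)$ and $Y_0=Y(\la_0,\mu_0)$. Multiply all the measures
$\nu_{\la,\mu}$ by one constant so that $\nu=\nu_{\la_0,\mu_0}$ is a probability
measure. Choose $\eta<1/4$ so that $\nu(S)<21\eta$ implies $m(S)<\e$. By
Theorem~\ref{full} there are compact sets $E\subset X_0$ and $E'\subset Y_0$ with
$$\nu(E)+\nu(E')>1-\eta .$$

Choose $C$ so that $\la_0,\mu_0\in\DC$ and $\mu_0$ is a density point of $\DC$.
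By Lemma~\ref{persist} and its counterpart at $\infty$, there is $\rho<\e/2$ such
that the following hold whenever $|\la-\la_0|\le\rho$ and $|\mu-\mu_0|\le\rho$:
\begin{itemize}
\item $\la\ne1$, $\mu\ne0,1$, $\la\mu\ne1$, and $\|\nu_{\la,\mu}-\nu\|<\eta$;
\item $E\subset X(\la_0,\mu)$;
\item $E'\subset Y(\la,\mu)$ if $\mu\in\DC$.
\end{itemize}
Let $\Omega=\D\cap B(\mu_0,\rho)$, and let $\Sigma\subset\partial\Omega$ be the set
of $\mu\in\DC$ with $|\mu-\mu_0|<\rho$. Since $\mu_0$ is a density point of
$\Sigma$, we can fix a point $\mu_*\in\Omega$ on the radius to $\mu_0$ at which the
harmonic measure $\om$ of $\Omega$ satisfies $\om(\Sigma)>1-\eta$.

Now let $\la'$ be a standard perturbation of $\la_0$ of large index, so that
$|\la'-\la_0|<\rho$. By Lemma~\ref{inside} we may assume that
$\nu(E\sm X(\la',\mu_*))<\eta$, and hence
\begin{equation}\label{center}
a_{\la'}(\mu_*)\ge\nu(E)-2\eta .
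\end{equation}
On the unit circle $\om$ is absolutely continuous. So by Lemma~\ref{small} we may
also assume that
\begin{equation}\label{smallr}
\om\{\mu\in\Sigma: r(\la',\mu)\ge\e/2\}<1/4 .
\end{equation}

Consider the function $u=\nu(E)+2\eta-a_{\la'}$ on $\partial\Omega$. It is at least
$-1$ everywhere. For $\mu\in\Sigma$ the set $X(\la',\mu)$ misses $E'$, so
$$a_{\la'}(\mu)\le1-\nu(E')+\eta\le\nu(E)+2\eta .$$
Thus $u\ge0$ on $\Sigma$. By Lemma~\ref{submean} and \eqref{center} we have
$\int u\,d\om\le4\eta$, and therefore $\int_\Sigma u\,d\om\le5\eta$. Hence the
part of $\Sigma$ where $u>20\eta$ has harmonic measure at most $1/4$. Since
$\om(\Sigma)>3/4$, we conclude from \eqref{smallr} that there is $\mu''\in\Sigma$
with
$$u(\mu'')\le20\eta,\qquad r(\la',\mu'')<\e/2 .$$

Put $X''=X(\la',\mu'')$. Then $\nu(X'')\ge\nu(E)-19\eta$. As $X''$ misses $E'$, we
get $\nu(X''\cap E)\ge\nu(E)-20\eta$, and so $\nu(X_0\sm X'')<21\eta$. Choose a
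compact set $E''\subset X''$ with $\nu(X_0\sm E'')<21\eta$. By Schwarz's lemma, the
boundary of the Siegel disk of $F_{\la',\mu''}$ at $0$ meets $B(0,\e/2)$. Hence
this map has a repelling periodic point in $B(0,\e/2)\sm\{0\}$.

Finally, let $\mu'\in\Sigma$ be a bounded type number very close to $\mu''$. The
periodic point persists, and $E''\subset X(\la',\mu')$ by Lemma~\ref{persist}.
Moreover $E'\subset Y(\la',\mu')$, and $\nu(Y_0\sm E')<\eta$. The pair
$(\la',\mu')$ is as required.
\end{proof}

We can now prove Theorem~\ref{main}. Let $\varphi(z)=|z|/(1+|z|)$, with
$\varphi(\infty)=1$, so that $1-\varphi(z)=\varphi(1/z)$. We first record a
consequence of the presence of a periodic point near $0$.

Suppose that $(\la,\mu)$ is tame and that $F_{\la,\mu}$ has a periodic point $z$
with $0<|z|<1/n$. Then $r(\la,\mu)\le4/n$ by Koebe's theorem. The Birkhoff
averages of $\varphi$ converge uniformly on compact subsets of $X(\la,\mu)$, and
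each limit is the mean of $\varphi\circ\psi$ over a circle $|w|=s<1$, where $\psi$
is the Riemann map of the Siegel disk. We have $\varphi(z)\le|z|^{1/4}$, and
normalized univalent functions are uniformly bounded in the Hardy space $H^{1/4}$
(Prawitz; see \cite{dur83}). Hence these limits are at most $C_1n^{-1/4}$, where
$C_1$ is an absolute constant. The symmetric statement holds at $\infty$.

Put $\e_n=2^{-n-3}\e$. Starting from $(\la_0,\mu_0)$, we construct tame pairs
$(\la^{(n)},\mu^{(n)})$ and nested compact neighborhoods $W_n$ of these pairs in
the torus $|\la|=|\mu|=1$. Denote the corresponding maps and sets by $F_n$, $X_n$
and $Y_n$. Let $W_0$ be a neighborhood of $(\la_0,\mu_0)$ of diameter less than
$\e$ on which $\la\mu\ne1$.

Given the pair of index $n-1$, apply Lemma~\ref{step}. Then apply its counterpart
at $\infty$, with a perturbation so small that the periodic point just created
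near $0$ persists. This gives a tame pair $(\la^{(n)},\mu^{(n)})$ in the interior
of $W_{n-1}$ such that
\begin{equation}\label{loss}
m(X_{n-1}\sm X_n)<\e_n,\qquad m(Y_{n-1}\sm Y_n)<\e_n,
\end{equation}
and $F_n$ has repelling periodic points in $\{0<|z|<1/n\}$ and in
$\{n<|z|<\infty\}$. Choose compact sets $E_n\subset X_n$ and $E_n'\subset Y_n$
with $m(E_n\cup E_n')>1-\e_n$. By the previous paragraph there is $t_n\ge n$ such
that for $F=F_n$ we have
\begin{equation}\label{birk}
\begin{aligned}
\frac1{t_n}\sum_{k<t_n}\varphi(F^k(z))&<2C_1n^{-1/4}&&\text{for all }z\in E_n,\\
\frac1{t_n}\sum_{k<t_n}\varphi(F^k(z))&>1-2C_1n^{-1/4}&&\text{for all }z\in E_n'.
\end{aligned}
\end{equation}
Choose $W_n\subset W_{n-1}$ so small that for all parameters in $W_n$ the
inequalities \eqref{birk} hold, both periodic points persist in the stated
regions, and neither multiplier is a root of unity of order at most $n$.

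Let $(\la,\mu)\in\bigcap_nW_n$ and $F=F_{\la,\mu}$. Both multipliers are
irrationally neutral, and periodic points accumulate at $0$ and at $\infty$. So
both fixed points are Cremer points. There are no other non-repelling cycles and
no Herman rings, so $J(F)=\hC$ by Sullivan's theorem. This proves (1).

Let $A$ and $A'$ be the sets on which the empirical measures at the times $t_n$
converge to $\de_0$ and to $\de_\infty$, respectively. They are disjoint Borel
sets, and they are completely invariant since $t_n\to\infty$. By \eqref{loss}, the
choice of $E_n,E_n'$ and the Borel--Cantelli lemma, almost every point lies either
in $E_n$ for all large $n$ or in $E_n'$ for all large $n$. By \eqref{birk} it lies
in $A$ in the first case and in $A'$ in the second. This proves (2).

The same argument shows that almost every point of $\bigcap_nX_n$ lies in $A$ and
almost every point of $\bigcap_nY_n$ lies in $A'$. By \eqref{loss},
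$$m(X_0\sm A)<\e/2,\qquad m(Y_0\sm A')<\e/2 .$$
Since $m(X_0\cup Y_0)=1$, we get $m(A\,\triangle\,X_0)<\e$. We may assume from the
start that $\e<\min(m(X_0),m(Y_0))$, and then $A$ and $A'$ have positive area. If
$U$ is a non-empty open set, then $F^k(U)=\hC$ for some $k$, and so
$F^k(U\cap A)=A$. Hence $U\cap A$ has positive area, and so does $U\cap A'$. This
proves (3) and completes the proof of Theorem~\ref{main}. \qed

\medskip

It remains to prove Theorem~\ref{many}. We use three known results.

\begin{enumerate}
\item[(i)] (Gauthier \cite{gau14}) Given $2d-2$ quadratic polynomials with
connected Julia sets, there is a rational map $f$ of degree $d$ with simple
critical points $c_1,\dots,c_{2d-2}$ such that, for each $i$, some iterate of $f$
has a quadratic-like restriction with critical point $c_i$ which is hybrid
equivalent to the $i$-th polynomial.
\item[(ii)] (Avila--Cheraghi \cite{ac18}) There is $N$ such that, if all partial
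quotients of $\la$ are at least $N$, then $P_\la$ is uniquely ergodic on the
closure of its finite critical orbit. In the Cremer case the invariant measure is
$\de_0$.
\item[(iii)] (Buff--Ch\'eritat \cite{bc12}) For all large $N$ there are Cremer
polynomials $P_\la$ with $|J(P_\la)|>0$ and all partial quotients at least $N$.
There are uncountably many of them, since the construction involves infinitely
many free choices.
\end{enumerate}

By (iii) we can choose $2d-2$ such polynomials whose rotation numbers, together
with $1$, are linearly independent over $\mathbb Q$. Let $f$ be given by (i). The
$i$-th Cremer point gives a Cremer cycle $O_i$ of $f$. Rotation numbers of neutral
fixed points are preserved by orientation preserving conjugacies \cite{nai82}. So
the independence shows that the cycles $O_i$ are distinct. By \cite{shi87}, $f$
has no other non-repelling cycle and no Herman ring. Hence $J(f)=\hC$.

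Let $\Lambda_i$ be the closure of the orbit of $c_i$. By (ii), the only invariant
probability measure on $\Lambda_i$ is the uniform measure on $O_i$. Since every
non-empty compact forward invariant set carries an invariant measure, the sets
$\Lambda_i$ are pairwise disjoint. In particular their union, which contains
$PC(f)$, is not the whole sphere.

Apply Theorem~\ref{old} to the $i$-th polynomial. Quasiconformal maps preserve
null sets, so the $i$-th small Julia set has positive area and almost all of its
orbits converge to $\Lambda_i$. As $2d-2\ge2$, the map $f$ is not ergodic. By
Theorem~\ref{old} applied to $f$, almost every orbit converges to
$\bigcup_i\Lambda_i$, hence to a single $\Lambda_i$. By unique ergodicity it
equidistributes on $O_i$. Such an orbit is not dense. Finally, almost no point of
the non-empty open set $\hC\sm\bigcup_i\Lambda_i$ is recurrent, so $f$ is not
conservative. This completes the proof of Theorem~\ref{many}. \qed

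\begin{thebibliography}{BBCO10}

\bibitem[Ast94]{ast94} K. Astala, \emph{Area distortion of quasiconformal
mappings}, Acta Math. \textbf{173} (1994), 37--60.

\bibitem[AC18]{ac18} A. Avila and D. Cheraghi, \emph{Statistical properties of
quadratic polynomials with a neutral fixed point}, J. Eur. Math. Soc. \textbf{20}
(2018), 2005--2062.

\bibitem[AL22]{al22} A. Avila and M. Lyubich, \emph{Lebesgue measure of Feigenbaum
Julia sets}, Ann. of Math. \textbf{195} (2022), 1--88.

\bibitem[BBCO10]{bbco} A. Blokh, X. Buff, A. Ch\'eritat and L. Oversteegen,
\emph{The solar Julia sets of basic quadratic Cremer polynomials}, Ergodic Theory
Dynam. Systems \textbf{30} (2010), 51--65.

\bibitem[BL91]{bl91} A. Blokh and M. Lyubich, \emph{Measurable dynamics of
$S$-unimodal maps of the interval}, Ann. Sci. \'Ecole Norm. Sup. \textbf{24}
(1991), 545--573.

\bibitem[BC04]{bc04} X. Buff and A. Ch\'eritat, \emph{Upper bound for the size of
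quadratic Siegel disks}, Invent. Math. \textbf{156} (2004), 1--24.

\bibitem[BC11]{bc11} X. Buff and A. Ch\'eritat, \emph{A new proof of a conjecture
of Yoccoz}, Ann. Inst. Fourier \textbf{61} (2011), 319--350.

\bibitem[BC12]{bc12} X. Buff and A. Ch\'eritat, \emph{Quadratic Julia sets with
positive area}, Ann. of Math. \textbf{176} (2012), 673--746.

\bibitem[CG93]{cg93} L. Carleson and T. Gamelin, \emph{Complex dynamics},
Springer, 1993.

\bibitem[DL22]{dl22} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for
neutral renormalization}, arXiv:2210.09280.

\bibitem[DL26]{dl26} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for
neutral renormalization. Variation I: Sector renormalization}, preprint, 2026.

\bibitem[Dur83]{dur83} P. Duren, \emph{Univalent functions}, Springer, 1983.

\bibitem[Gau14]{gau14} T. Gauthier, \emph{Higher bifurcation currents, neutral
cycles, and the Mandelbrot set}, Indiana Univ. Math. J. \textbf{63} (2014),
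917--937.

\bibitem[Lim23]{lim23} W. R. Lim, \emph{Rigidity of J-rotational rational maps and
critical quasicircle maps}, arXiv:2308.07217.

\bibitem[Lyu83]{lyu83} M. Lyubich, \emph{On the typical behavior of trajectories
of a rational mapping of the sphere}, Soviet Math. Dokl. \textbf{27} (1983),
22--25.

\bibitem[Lyu87]{lyu87} M. Lyubich, \emph{The measurable dynamics of the
exponential}, Siberian Math. J. \textbf{28} (1987), 780--793.

\bibitem[Lyu92]{lyu92} M. Lyubich, \emph{Measure and dimension of Julia sets}, in:
Problems in holomorphic dynamics (B. Bielefeld and M. Lyubich, eds.), Stony Brook
IMS Preprint 1992/7, arXiv:math/9205209.

\bibitem[MSS83]{mss83} R. Ma\~n\'e, P. Sad and D. Sullivan, \emph{On the dynamics
of rational maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 193--217.

\bibitem[McM94]{mcm94} C. McMullen, \emph{Complex dynamics and renormalization},
Annals of Math. Studies 135, Princeton Univ. Press, 1994.

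\bibitem[McM98]{mcm98} C. McMullen, \emph{Self-similarity of Siegel disks and
Hausdorff dimension of Julia sets}, Acta Math. \textbf{180} (1998), 247--292.

\bibitem[Mil93]{mil93} J. Milnor, \emph{Geometry and dynamics of quadratic
rational maps}, Experiment. Math. \textbf{2} (1993), 37--83.

\bibitem[Nai82]{nai82} V. A. Naishul$'$, \emph{Topological invariants of analytic
and area-preserving mappings and their application to analytic differential
equations in $\C^2$ and $\C P^2$}, Trudy Moskov. Mat. Obshch. \textbf{44} (1982),
235--245.

\bibitem[Pet96]{pet96} C. L. Petersen, \emph{Local connectivity of some Julia sets
containing a circle with an irrational rotation}, Acta Math. \textbf{177} (1996),
163--224.

\b
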